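\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Hd}{H^{1,2}_d}
\newcommand{\Wd}{W^{1,2}_d}
\newcommand{\HH}{H^{1,2}_{\mathrm H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Failure of the Poincar\'e lemma on Ricci limit spheres]{Failure of the Poincar\'e lemma on noncollapsed Ricci limit spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
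\begin{abstract}
Differential forms and de Rham cohomology on metric measure spaces with a lower Ricci curvature bound were defined by Gigli. We show that the Poincar\'e lemma and the de Rham theorem fail for this theory even on noncollapsed Ricci limit spaces which are topological manifolds. For every $n\geq 10$ we construct a noncollapsed limit of smooth metrics on $S^n$ with $\Ric\geq 1$ which is homeomorphic to $S^n$ and has infinite dimensional de Rham cohomology in all degrees $4\leq p\leq n-4$. On the same space the weak and the strong exterior derivative are different.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Gigli developed a second order calculus on $\RCD$ spaces, which are metric measure spaces with a synthetic lower Ricci curvature bound \cite{Gigli}. It applies in particular to Ricci limit spaces (see also \cite{Honda}). Among its objects are square integrable differential forms, an exterior derivative and de Rham cohomology groups $H^p_{\dR}$. On a closed Riemannian manifold these are the classical groups. On a singular space their definition is purely analytic. It leaves open whether closed forms are locally exact and whether the groups have a topological meaning.

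Two restrictions on a de Rham theorem are known. First, by the work of Cheeger \cite{Cheeger}, square integrable forms on a cone compute intersection cohomology rather than singular cohomology (cf.\ Remark \ref{rem:cones}). Second, Perelman \cite{Perelman} and Menguy \cite{Menguy} showed that noncollapsed spaces with a lower Ricci bound can have unbounded or infinite topology. For this reason Sobolev forms cannot be expected to embed compactly into $L^2$, an observation which is attributed to Kapovitch in the introduction of \cite{Gigli}. Both phenomena are caused by topology. In the positive direction, $L^2$ forms compute singular cohomology on closed Lipschitz manifolds \cite{Teleman}. On Alexandrov spaces they compute intersection homology under a local bi-Lipschitz assumption \cite{Lott}; see also the recent paper \cite{Alex}. The case of $1$-forms on noncollapsed limits of $4$-manifolds with bounded Ricci curvature is treated in \cite{HM}. The problem that remains is whether the de Rham cohomology of a noncollapsed $\RCD$ space is a topological invariant, and in particular whether the Poincar\'e lemma and the de Rham theorem hold when the space is a topological manifold.

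We show that the answer is negative. For every $n\geq 10$ we construct a noncollapsed limit $X$ of smooth metrics on $S^n$ with $\Ric\geq 1$. It is homeomorphic to $S^n$ and smooth outside a standard subsphere $\Sigma$ of codimension $7$. Its singular and intersection cohomology are therefore those of $S^n$. Nevertheless
\[
\dim H^p_{\dR}(X)=\infty\qquad\text{for all } 4\leq p\leq n-4,
\]
and in each of these degrees there is a closed form which is not exact near any point of $\Sigma$ (Theorem \ref{thm:main}). For $n=9$ the same holds with $p=5$. We also show that the equality $\Hd=\Wd$ of the two Sobolev spaces of forms fails on $X$ (Theorem \ref{thm:HW}). We do not decide the remaining degrees and dimensions for topological manifolds.

The space $X\setminus\Sigma$ is a family of $6$-spheres over a hemisphere. Each fibre contains a $3$-sphere of radius about $\sqrt\eps$, where $\eps$ is a positive function on the hemisphere. Extending the normalized volume form of this $3$-sphere as a closed form to a fixed neighbourhood costs an energy of order $|\log\eps|$, and its Thom form costs $1/|\log\eps|$. If $\eps$ tends to zero extremely fast along some directions towards $\Sigma$ and only polynomially along others, these two forms give rise to a pair of dual cohomology classes. The main point is to allow such a rapid variation of $\eps$ under a lower Ricci bound.

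Several ingredients have precedents. Doubly warped resolutions of cones over products of spheres are used in \cite{Otsu}, and smoothings whose scale varies along a singular edge in \cite{LiNaber}. Our smoothing of $\Sigma$ follows Colding and Naber \cite[Lemma 2.1]{CN}, whose method handles slowly varying fibres. Our pairs of forms are modelled on Zhikov's examples for the Lavrentiev phenomenon \cite{Zhikov}, which were extended to differential forms in \cite{BS}.

In Section \ref{sec:ricci} we define the metrics and prove the Ricci bound (Theorem \ref{thm:ricci}). In Section \ref{sec:limit} we show that their completions are spheres and limits of smooth spheres (Theorem \ref{thm:limit}). In Section \ref{sec:forms} we recall Gigli's definitions, construct the forms and prove the main results.

\section{A lower Ricci bound for families of six-spheres}\label{sec:ricci}

Throughout the paper we fix $m\geq 3$ and put $n:=m+6$. We write $g_k$ for the round metric of the unit sphere $S^k$. We also fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. In this section $C$ denotes constants which depend only on $m$.

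\subsection{A family of metrics on the six-sphere}

For $y=(y_1,y_2)\in S^6\subset\R^3\times\R^4$ we define $r\in[0,\pi/2]$ by $|y_1|=\sin r$. Then $g_6=dr^2+\sin^2r\,g_2+\cos^2r\,g_3$.

\begin{defn}
For $0<\eps\leq 1$ we put
\begin{align*}
w&:=(\sin^2r+\eps^2\cos^2r)^{1/2}, & Q&:=1+\eps^2w^{-3},\\
k_\eps&:=w^{-1}(dr^2+\sin^2r\,g_2)+w\cos^2r\,g_3, & h_\eps&:=e^{2(1-w)/5}k_\eps.
\end{align*}
\end{defn}

\begin{rem}\label{rem:fibre}
\begin{enumerate}
\item The function $w$ is smooth on $S^6$, and $\max(\eps,\sin r)\leq w\leq 1$. We have
\[
wk_\eps=g_6-(1-\eps^2)\bigl(|y_2|^2|dy_2|^2-(y_2\cdot dy_2)^2\bigr).
\]
Hence $k_\eps$ and $h_\eps$ are smooth metrics on $S^6$ which depend smoothly on $\eps$, and $h_1=g_6$.
\item We have $k_\eps\leq h_\eps\leq\frac32k_\eps$, and $k_\eps$ has the same volume form as $g_6$.
\item The diameter of $h_\eps$ is bounded independently of $\eps$, because $(\sin r)^{-1/2}$ is integrable and $\{r=\pi/2\}$ is a unit $2$-sphere.
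\end{enumerate}
\end{rem}

\begin{lem}\label{lem:fibre}
With respect to $h_\eps$ the following estimates hold.
\begin{enumerate}
\item $\Ric(h_\eps)\geq\frac13Q\,h_\eps$.
\item $\Delta\log w\geq w^{-1}-8$ and $|d\log w|^2+|\nabla^2\log w|\leq Cw^{-1}$.
\item If $Z$ is the function $\del_\eps\log w$ or the endomorphism $E:=\frac12h_\eps^{-1}\del_\eps h_\eps$, then
\[
|Z|\leq Cw^{-1},\qquad|\del_\eps Z|\leq Cw^{-2},\qquad|\nabla Z|\leq C\eps w^{-5/2}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
By continuity we may assume $0<r<\pi/2$. We first compute with $k_\eps$. Put $\tau:=1-\eps^2w^{-2}\in[0,1]$ and $P:=w^{-2}-1\geq0$. Then
\[
\del_r\log w=\tau\cot r,\qquad\del_r\tau=2\tau(1-\tau)\cot r,\qquad\tau\cot^2r=P.
\]
Let $f_2:=w^{-1/2}\sin r$ and $f_3:=w^{1/2}\cos r$, and let a dot denote the arc length derivative $w^{1/2}\del_r$. We obtain
\begin{align*}
\ddot f_2/f_2&=-w\bigl(1-\tfrac\tau2+(1-\tau)P\bigr), &
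(1-\dot f_2^2)/f_2^2&=w\bigl(1+(1-\tfrac\tau4)P\bigr),\\
\ddot f_3/f_3&=-w\bigl(1+2\tau-\tfrac{1-\tau}2P\bigr), &
(1-\dot f_3^2)/f_3^2&=w\bigl(1+2\tau+(1-\tfrac\tau4)P\bigr)
\end{align*}
and $\dot f_2\dot f_3/(f_2f_3)=w(1-\frac\tau2)(\frac P2-1)$. The eigenvalues of $\Ric(k_\eps)$ in the directions of $\del_r$, $S^2$ and $S^3$ are therefore
\begin{align*}
-2\frac{\ddot f_2}{f_2}-3\frac{\ddot f_3}{f_3}&=w\Bigl(5+5\tau+\frac{1-\tau}2P\Bigr),\\
-\frac{\ddot f_2}{f_2}+\frac{1-\dot f_2^2}{f_2^2}-3\frac{\dot f_2\dot f_3}{f_2f_3}&=w\Bigl(5-2\tau+\frac{1-\tau}2P\Bigr),\\
-\frac{\ddot f_3}{f_3}+2\frac{1-\dot f_3^2}{f_3^2}-2\frac{\dot f_2\dot f_3}{f_2f_3}&=w\Bigl(5+5\tau+\frac{1+\tau}2P\Bigr).
\end{align*}
All three are at least $\frac12\eps^2w^{-3}+\frac52w$. In the same directions $\nabla^2w$ has the eigenvalues
\[
(1-\tfrac\tau2)(1-w^2)-\tau w^2,\qquad(1-\tfrac\tau2)(1-w^2),\qquad\tfrac\tau2(1-w^2)-\tau w^2,
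\]
and $|dw|^2=\tau w(1-w^2)$. With respect to $k_\eps$ we thus have
\begin{equation}\label{eq:w}
-w\,k_\eps\leq\nabla^2w\leq k_\eps,\qquad\Delta w\geq3-7w,\qquad|dw|^2\leq w.
\end{equation}
The formula for a conformal change in dimension $6$ now gives
\begin{align*}
\Ric(h_\eps)&=\Ric(k_\eps)+\tfrac45\nabla^2w+\tfrac4{25}dw^2+\bigl(\tfrac15\Delta w-\tfrac4{25}|dw|^2\bigr)k_\eps\\
&\geq\Bigl(\tfrac12\eps^2w^{-3}+\tfrac35+\bigl(\tfrac52-\tfrac45-\tfrac75-\tfrac4{25}\bigr)w\Bigr)k_\eps
\geq\tfrac12Q\,k_\eps\geq\tfrac13Q\,h_\eps.
\end{align*}
This is (i). In the same way
\[
e^{2(1-w)/5}\Delta_{h_\eps}\log w=\frac{\Delta w}{w}-\frac{|dw|^2}{w^2}-\frac45\frac{|dw|^2}{w}\geq\frac2w-8,
\]
which implies the first estimate in (ii). The second one follows directly from \eqref{eq:w}.

For (iii) let $\Psi:=\del_\eps\log w=\eps w^{-2}\cos^2r$. The estimates for $\Psi$ follow from $\eps\leq w$, $|dr|\leq1$ and (ii). Let $\Pi$ be the projection onto the $S^3$-directions. It does not depend on $\eps$, and
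\[
E=\Psi\cdot\bigl(\Pi-(\tfrac12+\tfrac w5)\id\bigr).
\]
In a warped product $|\nabla\Pi|$ is bounded by a multiple of the logarithmic derivative of the warping function. Hence $|\nabla\Pi|\leq C(w^{-1/2}+\tan r)$. The factor $\cos^2r$ in $\Psi$ absorbs $\tan r$, and the estimates for $E$ follow.
\end{proof}

\subsection{The Ricci curvature of the total space}

Let $B=\{x=(x',s)\in S^m\subset\R^m\times\R\mid s>0\}$ be the open hemisphere with its round metric $b$. The height function satisfies $|ds|^2=1-s^2$ and $\nabla^2s=-s\,b$. We put $X^\circ:=B\times S^6$ and consider metrics
\begin{equation}\label{eq:ansatz}
g=G_B+G_F,\qquad G_B=e^{2v}b,
\end{equation}
where $v$ is a smooth function on $X^\circ$ and $G_F$ is a metric on $S^6$ which depends smoothly on $x\in B$. Indices $i,j$ refer to $B$ and indices $\mu,\nu$ to $S^6$. We put $S_i:=\frac12G_F^{-1}\del_iG_F$. For fixed $y\in S^6$ this is a $1$-form $S$ on $B$ with values in $\operatorname{End}(T_yS^6)$.

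\begin{lem}\label{lem:formula}
Let $\nabla^B$ and $\nabla^F$ be the Levi-Civita connections of $G_B$ for fixed $y$ and of $G_F$ for fixed $x$. The Ricci tensor of $g$ has the components
\begin{align*}
R_{ij}&=\Ric(G_B)_{ij}-\nabla^B_i\tr S_j-\tr(S_iS_j)-\bigl(\Delta_{G_F}v+m|d_Fv|^2_{G_F}\bigr)(G_B)_{ij},\\
R_{\mu\nu}&=\Ric(G_F)_{\mu\nu}-m\bigl(\nabla^F_\mu\del_\nu v+\del_\mu v\,\del_\nu v\bigr)-G_B^{ij}\bigl(\nabla^B_iS_j+(\tr S_i)S_j\bigr)_{\mu\nu},\\
R_{i\mu}&=\nabla^F_\nu(S_i)^\nu_\mu-\del_\mu\tr S_i-(m-1)\del_i\del_\mu v+(\tr S_i)\del_\mu v+(m-2)(S_i)^\nu_\mu\del_\nu v.
\end{align*}
In the last term of $R_{\mu\nu}$ an index of the endomorphism is lowered with $G_F$ after differentiation.
\end{lem}
\begin{proof}
Besides those of $G_B$ and $G_F$, the Christoffel symbols of $g$ are
\[
\Gamma_{i\mu}^\nu=(S_i)^\nu_\mu,\quad\Gamma_{\mu\nu}^i=-G_B^{ij}(S_j)_{\mu\nu},\quad\Gamma_{i\mu}^j=\delta_i^j\del_\mu v,\quad\Gamma_{ij}^\mu=-(G_B)_{ij}G_F^{\mu\nu}\del_\nu v.
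\]
Inserting them into the coordinate formula for the Ricci tensor gives the claim.
\end{proof}

\begin{defn}\label{defn:metric}
For $\alpha\in C^\infty(B)$ we define the norm
\[
\|\alpha\|:=\sup_B\bigl(s^{-1}|\alpha|+|d\alpha|+s|\nabla^2\alpha|\bigr).
\]
Let $\alpha\geq0$ with $\|\alpha\|\leq\frac12$, and let $\eps_0\in[0,\frac12]$ be a constant such that $\eps:=\eps_0+\alpha^{12}$ is positive on $B$. We regard $w$ and $Q$ as functions on $X^\circ$ by inserting $\eps=\eps(x)$. With $\kappa:=\frac1{20}$ we define
\[
g(\alpha,\eps_0):=e^{2v}b+\kappa^2s^2h_\eps,\qquad v:=-\alpha^9\log w.
\]
\end{defn}

Note that a bound on $\|\alpha\|$ gives no bound on $d\log\eps$. The factor $e^{2v}$ will compensate the negative curvature which is caused by the variation of $\eps$.

\begin{thm}[Ricci bound]\label{thm:ricci}
There is $a_0\in(0,\frac12]$, depending only on $m$, such that for $\|\alpha\|\leq a_0$ the metric $g=g(\alpha,\eps_0)$ satisfies $\Ric(g)\geq2g$ and $1\leq e^v\leq1+s$.
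\end{thm}
\begin{proof}
We take norms and covariant derivatives with respect to $b$ and $h:=h_{\eps(x)}$, and indicate the direction of differentiation by a subscript $B$ or $F$. Since $\alpha\leq a_0s$, we may assume that $\alpha$ is as small as we need. At a zero of $\alpha$ the functions $v$ and $\eps-\eps_0$ vanish together with their first two derivatives, so all error terms below are zero. At the other points we use
\[
|d\alpha|\leq1,\qquad|\nabla^2\alpha|\leq s^{-1}\leq\alpha^{-1},\qquad\alpha^{12}\leq\eps\leq w\leq1.
\]
In particular $|d\eps|\leq C\alpha^{11}$ and $|\nabla^2\eps|\leq C\alpha^{10}$. We also get $0\leq v\leq12\alpha^9|\log\alpha|\leq\alpha/2$. This shows $1\leq e^v\leq1+s$ and $G_B\leq2b$. Applying $1+z^3\geq z$ to $z=\eps^{2/3}/w$ gives
\begin{equation}\label{eq:Q}
Q\geq\alpha^8/w.
\end{equation}

We have $S=d\log s\otimes\id+T$ with $T:=d\eps\otimes E$. Lemma \ref{lem:fibre} yields
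\begin{align}
s^{-1}|T|+|T|^2+|\nabla_BT|&\leq C\alpha^{10}/w, & |S|&\leq C/\alpha,\label{eq:T}\\
\alpha^{-1}|d_Bv|+|\nabla_B^2v|&\leq C\alpha^6, & |d_Fv|^2&\leq C\alpha^{18}/w,\label{eq:v}\\
|\nabla_FT|^2+|d_Bd_Fv|^2&\leq C\alpha^{10}Q/w, & |\nabla_F^2v|&\leq C\alpha^9/w.\label{eq:mixed}
\end{align}
For the first estimate in \eqref{eq:mixed}, note that its left hand side is at most $C(\alpha^{22}\eps^2w^{-5}+\alpha^{16}w^{-1})$ and that $\alpha^{12}\leq w$. We now treat the three blocks in Lemma \ref{lem:formula}.

\emph{The base.} If we omit $v$ and $T$, then $(R_{ij})$ equals $(m-1)b-6s^{-1}\nabla^2s=(m+5)b$. By \eqref{eq:T} and \eqref{eq:v}, the sum of the first three terms of $R_{ij}$ differs from this by at most $C(\alpha^6+\alpha^{10}/w)$. By Lemma \ref{lem:fibre}(ii) the contribution of the last term is at least
\[
\frac{e^{2v}\alpha^9}{\kappa^2s^2}\Bigl(\frac{1-C\alpha^9}{w}-8\Bigr)b\geq\Bigl(\frac{2\alpha^9}{w}-C\alpha^7\Bigr)b.
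\]
For small $a_0$ we obtain
\begin{equation}\label{eq:base}
(R_{ij})\geq2G_B+\frac{\alpha^9}{w}\,b.
\end{equation}

\emph{The fibre.} We have $\Delta_b\log s+6|d\log s|^2\leq5s^{-2}$ and $e^{-2v}\leq1$. Using \eqref{eq:T}--\eqref{eq:mixed} and Lemma \ref{lem:fibre}(i), we get
\[
(R_{\mu\nu})\geq\bigl(\tfrac13Q-5\kappa^2-C\alpha^6-C\alpha^9/w\bigr)h.
\]
By \eqref{eq:Q} the two error terms are at most $C\alpha Q$. For small $a_0$ we obtain
\begin{equation}\label{eq:fibre}
(R_{\mu\nu})\geq\tfrac14Q\,h\geq2G_F+\tfrac15Q\,h.
\end{equation}

\emph{The mixed terms.} By \eqref{eq:T}--\eqref{eq:mixed} we have, for small $a_0$,
\[
|(R_{i\mu})|^2\leq C\bigl(|\nabla_FT|^2+|d_Bd_Fv|^2+|S|^2|d_Fv|^2\bigr)\leq C\frac{\alpha^{10}Q}{w}\leq\frac{\alpha^9}{w}\cdot\frac Q5.
\]
Together with \eqref{eq:base} and \eqref{eq:fibre}, this shows that $\Ric(g)-2g$ is positive semidefinite.
\end{proof}

\section{Singular spheres as Ricci limit spaces}\label{sec:limit}

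\subsection{The metric completion}

The map $((x',s),y)\mapsto(x',sy)$ identifies $X^\circ$ with the complement of $\Sigma:=S^{m-1}\times\{0\}$ in $S^n\subset\R^m\times\R^7$. The round metric becomes $b+s^2g_6$. The projection to $B$ extends to a continuous map $S^n\to\overline B$, which identifies $\Sigma$ with $\del B$.

\begin{defn}
Let $A>0$. A metric of the form \eqref{eq:ansatz} is called \textit{$A$-bounded} if $1\leq e^v\leq1+s$ and if every fibre $(S^6,G_F)$ has diameter at most $As$ and volume at most $As^6$.
\end{defn}

By Remark \ref{rem:fibre}, the metrics of Theorem \ref{thm:ricci} are $A$-bounded for a universal constant $A$.

\begin{lem}\label{lem:completion}
\begin{enumerate}
\item The completion of an $A$-bounded metric is $S^n$ with its usual topology.
\item If $A$-bounded metrics converge locally uniformly on $X^\circ$ to an $A$-bounded metric, then their distance functions converge uniformly and their volume measures converge in total variation.
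\end{enumerate}
\end{lem}
\begin{proof}
Using curves on which $y$ is constant and curves in a fibre, we get
\[
d_b(x,\tilde x)\leq d_g\bigl((x,y),(\tilde x,\tilde y)\bigr)\leq2d_b(x,\tilde x)+A\min\bigl(s(x),s(\tilde x)\bigr).
\]
Hence the completion adds exactly one point for each point of $\del B$. The resulting bijection from $S^n$ to the completion is continuous, and therefore a homeomorphism.

For (ii) let $\sigma>0$ be small and let $d^\sigma_g$ be the intrinsic distance of the compact set $K_\sigma:=\{s\geq\sigma\}$. We claim that $d_g\leq d_g^\sigma\leq d_g+C\sigma$ on $K_\sigma$, where $C$ depends only on $A$ and $m$. Consider a curve in $X^\circ$ with end points in $K_\sigma$ which leaves $K_\sigma$. Let $(x,y)$ and $(\tilde x,\tilde y)$ be its first and last point on $\{s=\sigma\}$. The part between them has length at least $d_b(x,\tilde x)$. The points $x$ and $\tilde x$ can be joined inside $\{s=\sigma\}$ by a curve of $b$-length at most $d_b(x,\tilde x)+\pi\sigma$. We replace the part in question by the lift of this curve with constant $y$, followed by a shortest curve in the fibre. The new part has length at most $(1+\sigma)(d_b(x,\tilde x)+\pi\sigma)+A\sigma$, which proves the claim.

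Moving along a meridian of $B$ takes every point into $K_\sigma$ within distance $C\sigma$, and the complement of $K_\sigma$ has volume at most $C\sigma^7$. For fixed $\sigma$ the distances $d^\sigma_g$ and the volume densities converge uniformly on $K_\sigma$. Letting $\sigma\to0$ gives (ii).
\end{proof}

\subsection{Approximation by smooth metrics}

The next lemma adapts \cite[Lemma 2.1]{CN} to our situation.

\begin{lem}\label{lem:smoothing}
Let $g=g(\alpha,\eps_0)$ with $\|\alpha\|\leq a_0$ and $\eps_0>0$, and suppose that $\alpha=0$ on $\{s\leq s_0\}$ for some $s_0\in(0,1)$. Then $g$ is a locally smooth limit of $A$-bounded metrics with $\Ric\geq1$ whose completions are smooth Riemannian manifolds diffeomorphic to $S^n$. Here $A$ is a universal constant.
\end{lem}
\begin{proof}
For $\eps\in[\eps_0,1]$ choose $c_\eps>0$ such that $c_\eps^2h_\eps$ has the same volume as $h_{\eps_0}$. By Remark \ref{rem:fibre} we have $\frac23\leq c_\eps^2\leq\frac32$, so these metrics have $\Ric\geq\frac29$. By Moser's theorem \cite{Moser} we can pull them back by an isotopy so that their volume forms agree. After a reparametrization we get a smooth family $(\hat h_t)_{t\in\R}$ with constant volume form and $\Ric\geq\frac29$ such that
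\[
\hat h_t=h_{\eps_0}\ \text{ for } t\geq1,\qquad\hat h_t=c_1^2F^*g_6\ \text{ for } t\leq0,
\]
where $F$ is a diffeomorphism of $S^6$.

Let $0<a\leq\frac12$ and $0<s_1<s_0$, and put $t:=a\log(s/s_1)$. The function $\min\{s/c_1,\kappa s(1+e^{-t})\}$ of $s$ is increasing and concave, and its only corner lies in $(0,s_1)$. Let $\Phi$ be a concave smoothing which changes it only near this corner. On $\{s\leq s_0\}$ we consider
\[
\hat g:=b+\Phi(s)^2\hat h_{t(s)}.
\]
We claim that $\Ric(\hat g)\geq2\hat g$ if $a$ is small, independently of $s_1$.

We apply Lemma \ref{lem:formula} with $v=0$ and $S=d\log\Phi\otimes\id+T$. Here $T$ is the product of $ds$ with a trace free endomorphism, and it vanishes unless $0\leq t\leq1$. We have $\nabla^2\Phi=\Phi''ds^2-s\Phi'b\leq0$. For $t\notin[0,1]$ the mixed terms are therefore zero, and
\begin{equation}\label{eq:warped}
(R_{ij})\geq2b-6\frac{\Phi''}{\Phi}ds^2,\qquad(R_{\mu\nu})\geq\Ric(\hat h_t)-5(1-s^2)\Phi'^2\hat h_t.
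\end{equation}
For $t<0$ we have $\Phi'\leq1/c_1$ and $\Phi\leq s/c_1$, so $(R_{\mu\nu})\geq5c_1^{-2}s^2\hat h_t\geq5G_F$. For $t\geq0$ we have $\Phi'\leq\frac1{10}$ and $\Phi\leq\frac s{10}$, so the right hand side of the second estimate is at least $\frac16\hat h_t\geq2G_F+\frac18\hat h_t$. This proves the claim for $t\notin[0,1]$.

Let now $0\leq t\leq1$, and let $D$ denote constants which depend only on $m$ and the family $\hat h_t$. We have
\[
|T|+|\nabla_FT|+s|\nabla_BT|\leq\frac{Da}{s},\qquad-\frac{\Phi''}{\Phi}=\frac{a(1-a)}{(1+e^t)s^2}\geq\frac a{8s^2}.
\]
Since $T$ is trace free, its only contribution to $R_{ij}$ is $-\tr(T_iT_j)$. Adding the contributions of $T$ to \eqref{eq:warped}, we get
\[
(R_{ij})\geq2b+\bigl(\tfrac34a-Da^2\bigr)s^{-2}ds^2,\qquad(R_{\mu\nu})\geq2G_F+\bigl(\tfrac18-Da\bigr)\hat h_t.
\]
The mixed block is the product of $s^{-1}ds$ with a $1$-form on $S^6$ of $\hat h_t$-norm at most $Da$. For small $a$ the claim follows.

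Fix such an $a$ and let $s_1\to0$. Then $\hat g\to g$ locally smoothly on $\{0<s\leq s_0\}$. We interpolate between $\hat g$ and $g$ with a fixed cut-off function on $\{s_0/2\leq s\leq s_0\}$. Since $\Ric(g)\geq2g$, the resulting metrics have $\Ric\geq1$ for small $s_1$. They are $A$-bounded for a universal $A$. Near $\Sigma$ they equal $b+s^2F^*g_6$, so their pullbacks by $\id\times F^{-1}$ extend smoothly to $S^n$.
\end{proof}

\begin{thm}\label{thm:limit}
There is $a_1\in(0,a_0]$ such that the following holds for every positive $\alpha\in C^\infty(B)$ with $\|\alpha\|\leq a_1$. The completion $X_\alpha$ of $(X^\circ,g(\alpha,0))$ is homeomorphic to $S^n$. With the Riemannian volume of $X^\circ$ as measure, it is a noncollapsed measured Gromov--Hausdorff limit of smooth metrics on $S^n$ with $\Ric\geq1$.
\end{thm}
\begin{proof}
For $k\geq2$ put $\alpha_k:=(1-\chi(ks))\alpha$. Then $\|\alpha_k\|\leq C\|\alpha\|$ with $C\geq 1$ independent of $k$ and $\alpha$, and we take $a_1:=a_0/C$. The metrics $g(\alpha_k,1/k)$ converge locally smoothly to $g(\alpha,0)$, and Lemma \ref{lem:smoothing} applies to each of them. We pass to a diagonal sequence and use Lemma \ref{lem:completion}. The volumes converge to the volume of $X^\circ$, which is positive.
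\end{proof}

\begin{rem}
By volume convergence \cite[Theorem 5.9]{CC} the measure on $X_\alpha$ is the $n$-dimensional Hausdorff measure. Thus $X_\alpha$ is a noncollapsed $\RCD(1,n)$ space in the sense of \cite{DPG}.
\end{rem}

\section{Differential forms on the singular spheres}\label{sec:forms}

\subsection{Sobolev forms and de Rham cohomology}

We recall the definitions from \cite[Section 3.5]{Gigli} for a compact $\RCD$ space $X$.

\begin{defn}
\begin{enumerate}
\item A \textit{test function} is a Lipschitz function whose Laplacian lies in $W^{1,2}(X)$. \textit{Test forms} and \textit{test vector fields} are finite sums of terms $f_0\,df_1\wedge\dots\wedge df_p$ and $f_0\nabla f_1$ respectively, where the $f_i$ are test functions. They are bounded.
\item A $p$-form $\beta\in L^2$ belongs to $\Wd$ if there is a $(p+1)$-form $d\beta\in L^2$ such that
\begin{align*}
\int d\beta(V_0,\dots,V_p)={}&\sum_i(-1)^{i+1}\int\beta(\dots,\hat V_i,\dots)\operatorname{div}V_i\\
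&+\sum_{i<j}(-1)^{i+j}\int\beta([V_i,V_j],\dots,\hat V_i,\dots,\hat V_j,\dots)
\end{align*}
for all test vector fields $V_i$. The divergences and brackets lie in $L^2$. Test forms belong to $\Wd$ and have the expected derivative. Their closure for the graph norm of $d$ is denoted by $\Hd$.
\item The \textit{de Rham cohomology} $H^p_{\dR}(X)$ is the space of closed $p$-forms in $\Hd$ modulo the $L^2$-closure of $d\Hd$.
\item The \textit{codifferential} $\delta$ is the adjoint of the restriction of $d$ to test forms. Test forms lie in its domain. Their closure for the norm $\|\beta\|_2+\|d\beta\|_2+\|\delta\beta\|_2$ is denoted by $\HH$.
\end{enumerate}
\end{defn}

From now on $X=X_\alpha$ is a space as in Theorem \ref{thm:limit}. Since $\Sigma$ is a closed null set and the calculus is local, $L^2$ forms on $X$ are the same as $L^2$ forms on the Riemannian manifold $X^\circ$. We write $\Omega_c$ for the smooth forms with compact support in $X^\circ$. They are test forms.

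\begin{lem}\label{lem:sobolev}
\begin{enumerate}
\item $\Omega_c$ is dense in $\Hd$.
\item Let $\zeta$ be a smooth form on $X^\circ$ with $\zeta,d\zeta\in L^2$. Then $\zeta\in\Wd$, and $\langle d\zeta,\beta\rangle=\langle\zeta,\delta\beta\rangle$ for all $\beta\in\HH$.
\end{enumerate}
\end{lem}
\begin{proof}
The functions $\phi_k:=1-\chi(ks)$ have compact support in $X^\circ$, tend to $1$ pointwise and satisfy $\|d\phi_k\|_2^2\leq Ck^{-5}$. A test form $\beta$ is bounded, so $\phi_k\beta\to\beta$ in the graph norm. Mollifying $\phi_k\beta$ on $X^\circ$ gives (i).

For (ii) we note that $\phi_k\zeta\to\zeta$ in $L^2$ and, by the Cauchy--Schwarz inequality, $d(\phi_k\zeta)\to d\zeta$ in $L^1$. The identity which defines $\Wd$ holds for the test form $\phi_k\zeta$. It passes to the limit because test vector fields are bounded. In the same way $\langle d(\phi_k\zeta),\beta\rangle=\langle\phi_k\zeta,\delta\beta\rangle$ passes to the limit for a test form $\beta$. The case $\beta\in\HH$ follows by density.
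\end{proof}

\begin{defn}
A smooth closed form $\eta\in L^2$ on $X^\circ$ \textit{allows truncation} if there are functions $\psi_k$ such that $\psi_k\eta\in\Omega_c$, $\psi_k\eta\to\eta$ in $L^2$ and $d(\psi_k\eta)\to0$ in $L^2$. Such a form lies in $\Hd$.
\end{defn}

\begin{lem}\label{lem:pairing}
Let $\eta\in L^2$ be a smooth closed $(n-p)$-form on $X^\circ$ and let $\beta$ be a $(p-1)$-form. Then $\int d\beta\wedge\eta=0$ in each of the following cases.
\begin{enumerate}
\item $\beta\in\Hd$.
\item The form $\eta$ allows truncation and is supported in an open set $U\subset X^\circ$, and $\beta$ and its distributional derivative $d\beta$ lie in $L^2(U)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $\beta\in\Omega_c$ this is Stokes' theorem, so (i) follows from Lemma \ref{lem:sobolev}. In case (ii) we have $\int d\beta\wedge\psi_k\eta=\pm\int\beta\wedge d(\psi_k\eta)\to0$.
\end{proof}

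\subsection{Tubes and the choice of $\alpha$}

Let $3\leq l\leq m$. We give the half space $\{z\in\R^l\mid z_l>0\}$ its hyperbolic metric and fix a geodesic which is a Euclidean semicircle. Normal coordinates along the geodesic identify the half space with $\R\times\R^{l-1}$. We write $t$ for the first coordinate and $\varrho$ for the hyperbolic distance from the geodesic. The set $N:=\{\varrho\leq4\}$ is bounded in $\R^l$, and its closure meets $\{z_l=0\}$ in two points. On $N$ the height $z_l$ is comparable to $e^{-|t|}$, because this is so on the geodesic and $\log z_l$ is $1$-Lipschitz for the hyperbolic metric. Let $D^l_+$ be a closed half ball which is a neighbourhood of $\overline N$ in $\{z_l\geq0\}$.

\begin{defn}
A \textit{tube of type $l$} is the image of $S^{m-l}\times N$ under a smooth embedding $S^{m-l}\times D^l_+\to\overline B$ for which the preimage of $\del B$ is $\{z_l=0\}$. For $l=m$ we replace $S^0$ by a point. We regard $t$ and $\varrho$ as functions on the tube. We call $\{\varrho\leq1\}$ its \textit{core} and $\{2\leq\varrho\leq3\}$ its \textit{shell}.
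\end{defn}

From now on constants may depend on the tube under consideration and on $\alpha$.

\begin{rem}\label{rem:tube}
\begin{enumerate}
\item Every open subset of $\overline B$ which meets $\del B$ contains the closure of a tube of any given type, since $S^{m-l}\subset\R^{m-1}$ has trivial normal bundle. The closure of a tube meets $\del B$ in a nowhere dense subset of $\del B$.
\item On a tube the functions $s$, $z_l$ and $e^{-|t|}$ are comparable. Translation in $t$ is a hyperbolic isometry, and the Euclidean volume form is $z_l^l$ times the hyperbolic one. For $f\geq0$ and $c\in\R$ we therefore have
\begin{equation}\label{eq:tube}
\int_{\text{tube}}f(t)\,s^{-c}\,d\vol_b\leq C\int_\R f(t)\,e^{(c-l)|t|}\,dt.
\end{equation}
\item Let $\xi\geq0$ be a smooth function of $\varrho$ with support in $(1,4)$ which equals $1$ on $[2,3]$. We extend it from the tube to $B$ by zero. By translation invariance its hyperbolic derivatives are bounded. Hence $s|d\xi|+s^2|\nabla^2\xi|\leq C$, and so $\|s\xi\|<\infty$.
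\end{enumerate}
\end{rem}

\begin{lem}\label{lem:alpha}
There are a locally finite family of disjoint tubes in $B$ and a positive function $\alpha\in C^\infty(B)$ with $\|\alpha\|\leq a_1$ which have the following properties.
\begin{enumerate}
\item Every open subset of $\overline B$ which meets $\del B$ contains infinitely many of the tubes of each type $3\leq l\leq m$.
\item The function $\eps=\alpha^{12}$ satisfies $\eps\leq\exp(-2s^{-m})$ on the core and $|\log\eps|\leq C(1+|t|)$ on the shell of each tube.
\end{enumerate}
\end{lem}
\begin{proof}
Enumerate the pairs $(V_i,l_i)$, $i\geq1$, which consist of a type and a member of a countable basis of $\overline B$ that meets $\del B$. By Remark \ref{rem:tube}(i) we can inductively choose a tube of type $l_i$ in $V_i\cap\{s<1/i\}$ which avoids the closures of the previous tubes. This family is locally finite in $B$ and satisfies (i). Let $\xi_i$ be the function of Remark \ref{rem:tube}(iii) for the $i$-th tube, and put
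\[
\alpha:=c_0\exp(-s^{-m})+\sum_{i\geq1}c_i\,s\,\xi_i.
\]
Each summand has finite norm, so we can choose $c_i\in(0,1)$ such that $\|\alpha\|\leq a_1$. On a core only the first summand is nonzero. On the $i$-th shell we have $c_is\leq\alpha\leq1$. This gives (ii).
\end{proof}

We fix these tubes and this function $\alpha$ for the rest of the paper.

\begin{lem}\label{lem:forms}
For each of the tubes, of type $l$, there are smooth forms $\omega$ of degree $m-l+4$ and $\zeta$ of degree $l+1$ on $X^\circ$, supported over the tube, such that with $\eta:=d\zeta$ the following hold.
\begin{enumerate}
\item The forms $\omega$ and $\eta$ are closed and lie in $L^2$, and $\int\omega\wedge\eta=\pm1$.
\item The form $\eta$ allows truncation. If $l\geq4$, then so does $\omega$.
\item If $l=3$, then $\zeta\in L^2$.
\end{enumerate}
\end{lem}
\begin{proof}
For a form $\beta$ on $X^\circ$ let $I(\beta)$ be the function on $B$ which is obtained by integrating $|\beta|^2_g$ over the fibres. Since $b\leq G_B\leq2b$, we have $\|\beta\|_2^2\leq C\int_BI(\beta)\,d\vol_b$.

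We start with the fibre directions. Let $\vartheta_2$ and $\vartheta_3$ be the pullbacks of the round volume forms of $S^2$ and $S^3$, normalized to have integral $1$. They are smooth on $\{r>0\}$ and on $\{r<\pi/2\}$ respectively. With respect to $h_\eps$ we have
\[
|dr|^2\leq w,\qquad|\vartheta_2|^2\leq Cw^2r^{-4},\qquad|\vartheta_3|^2\leq Cw^{-3}\cos^{-6}r,
\]
and the volume density in the variable $r$ is at most $Cr^2$. Passing to $\kappa^2s^2h_\eps$ multiplies the squared $L^2$-norm of a $q$-form on $S^6$ by $(\kappa s)^{6-2q}$. We define smooth forms on $X^\circ$ by
\[
\theta_3:=\chi(2r)\,\vartheta_3,\qquad\theta_2:=\lambda\,\vartheta_2,\qquad\text{where }\lambda:=\chi(-s^m\log r).
\]
The form $d\theta_3$ is supported in $\{\frac12\leq r\leq1\}$. Since $w\geq\max(\eps,\sin r)$, we get
\begin{equation}\label{eq:theta3}
I(\theta_3)\leq C\int_0^1\frac{r^2}{w^3}\,dr\leq C(1+|\log\eps|),\qquad I(d\theta_3)\leq Cs^{-2}.
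\end{equation}
Put $r_0:=\exp(-s^{-m})<\frac12$. The function $\lambda$ equals $0$ for $r\leq r_0^2$ and $1$ for $r\geq r_0$. It satisfies $|\del_r\lambda|\leq Cs^m/r$ and $|d_B\lambda|\leq C/s$. Over the core we have $\eps\leq r_0^2$, so $w\leq2r$ on the support of $\lambda$. Over the core we therefore get
\begin{equation}\label{eq:theta2}
I(\theta_2)\leq Cs^2,\qquad I(d\theta_2)\leq Cs^{2m}\int_{r_0^2}^{r_0}\frac{dr}{r}+C\int_0^{r_0}dr\leq Cs^m.
\end{equation}
The two integrals come from $\del_r\lambda$ and from $d_B\lambda$ respectively.

Next we define forms on the tube. Let $\mu$ be the pullback of a volume form of $S^{m-l}$ with integral $1$, where $\mu=1$ if $l=m$. Let $\nu$ be the pullback, in normal coordinates, of a top degree form on $\R^{l-1}$ which has integral $1$ and support in the open unit ball. Let $u:=\chi(\varrho-1)(1-\chi(t))$. The hyperbolic norms of $dt$, $du$ and $\nu$ are bounded, so with respect to $b$ we have
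\[
|\mu|\leq C,\qquad|dt|+|du|\leq Cs^{-1},\qquad|\nu|\leq Cs^{1-l}.
\]
The closed form $\nu$ is supported in the core. The support of $du$ lies in the union of the shell and a compact subset of $B$. By Lemma \ref{lem:alpha} we thus have $|\log\eps|\leq C(1+|t|)$ on the support of $du$.

We now define
\[
\omega:=d(u\,\mu\wedge\theta_3),\qquad\zeta:=\nu\wedge\theta_2,
\]
extended by zero. Then $\omega=du\wedge\mu\wedge\theta_3\pm u\,\mu\wedge d\theta_3$ and $\eta=\pm\nu\wedge d\theta_2$. By \eqref{eq:theta3} and \eqref{eq:theta2},
\[
I(\omega)\leq C(1+|t|)s^{-2},\qquad I(\eta)\leq Cs^{m+2-2l}\leq Cs^{2-l},\qquad I(\zeta)\leq Cs^{4-2l}.
\]
Since $l\geq3$, estimate \eqref{eq:tube} shows that $\omega,\eta\in L^2$. It also shows that $\zeta\in L^2$ if $l=3$.

On the support of $\eta$ we have $\varrho\leq1$ and $r<\frac12$, so $\omega=-\chi'(t)\,dt\wedge\mu\wedge\vartheta_3$ there. As $dt\wedge\mu\wedge\nu$ has top degree on $B$, we get
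\[
\omega\wedge\eta=\pm\bigl(\chi'(t)\,dt\wedge\mu\wedge\nu\bigr)\wedge\bigl(\del_r\lambda\,dr\wedge\vartheta_2\wedge\vartheta_3\bigr).
\]
With suitable orientations the second factor has integral $1$ over every fibre, and the first has integral $1$ over $B$. This proves (i) and (iii).

For (ii) let $\psi_k:=\chi(k^{-1}\log(1+t^2))$. These functions tend to $1$ pointwise and vanish for $|t|\geq e^k$, so $\psi_k\omega$ and $\psi_k\eta$ lie in $\Omega_c$. From $|\psi_k'|\leq Ck^{-1}(1+|t|)^{-1}$ we get $\int_\R(1+|t|)\psi_k'^2\,dt\leq C/k$. By \eqref{eq:tube},
\[
\|d\psi_k\wedge\eta\|_2^2\leq C\int_\R\psi_k'^2\,dt,\qquad\|d\psi_k\wedge\omega\|_2^2\leq C\int_\R(1+|t|)\,\psi_k'^2\,e^{(4-l)|t|}\,dt.
\]
The first expression tends to $0$, and so does the second if $l\geq4$.
\end{proof}

\subsection{Failure of the Poincar\'e lemma and of the de Rham theorem}

\begin{thm}\label{thm:main}
Let $n\geq9$ and let $X=X_\alpha$ with $\alpha$ as in Lemma \ref{lem:alpha}. Then $X$ is homeomorphic to $S^n$, is a smooth Riemannian manifold outside $\Sigma=S^{n-7}$, and is a noncollapsed limit of smooth metrics on $S^n$ with $\Ric\geq1$. Let $4\leq p\leq n-4$, where $p=5$ if $n=9$.
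\begin{enumerate}
\item The space $H^p_{\dR}(X)$ is infinite dimensional.
\item There is a closed $p$-form $\gamma\in\Hd$, smooth outside $\Sigma$, with the following property. For every open set $U\subset X$ which meets $\Sigma$, the form $\gamma|_U$ is not in the $L^2(U)$-closure of $\{d\beta|_U\mid\beta\in\Hd\}$.
\item If $n\geq11$, then $\gamma$ can be chosen so that (ii) remains true when $\beta$ runs through all forms in $L^2(U)$ whose distributional derivative on $U\setminus\Sigma$ lies in $L^2$.
\end{enumerate}
\end{thm}
\begin{proof}
The first assertions are contained in Theorem \ref{thm:limit}. We choose a type $l$ and, for every tube of this type, an ordering of the two closed forms of Lemma \ref{lem:forms}.

If $p\leq m$, we take $l:=m-p+4$, so that $4\leq l\leq m$, and use the pair $(\omega,\eta)$. If $p>m$, then $5\leq p\leq m+2$. We take $l:=p-2$, so that $3\leq l\leq m$, and use the pair $(\eta,\omega)$. In both cases we obtain an infinite sequence of pairs $(\gamma_i,\gamma_i^*)$ of smooth closed $L^2$ forms of degrees $p$ and $n-p$. Each $\gamma_i$ allows truncation and hence lies in $\Hd$. Since the tubes are disjoint, we have
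\begin{equation}\label{eq:dual}
\int\gamma_i\wedge\gamma_j^*=\pm\delta_{ij}.
\end{equation}
By Lemma \ref{lem:pairing}(i), integration against $\gamma_j^*$ vanishes on the $L^2$-closure of $d\Hd$. Hence the classes of the $\gamma_i$ are linearly independent, which proves (i).

For (ii) put $\gamma:=\sum_i2^{-i}\gamma_i/\|\gamma_i\|_2$. The sum converges in $\Hd$ and is locally finite on $X^\circ$. An open set $U$ which meets $\Sigma$ contains the preimage of an open subset of $\overline B$ which meets $\del B$. By Lemma \ref{lem:alpha} it therefore contains the support of some $\gamma_j^*$. Integration against $\gamma^*_j$ is a continuous functional on $L^2(U)$. It vanishes on all $d\beta|_U$, but by \eqref{eq:dual} not on $\gamma|_U$.

If $n\geq11$, then $m\geq5$, and so $l\geq4$ in both cases. Then the $\gamma_j^*$ allow truncation as well, and (iii) follows in the same way from Lemma \ref{lem:pairing}(ii).
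\end{proof}

\begin{rem}\label{rem:cones}
On spaces which are not manifolds, the Poincar\'e lemma fails in every degree $p\geq2$ for a simpler reason, which is contained in Cheeger's calculation for cones \cite{Cheeger}. Let $Y$ be the spherical suspension of $S^p\times S^{p+2}$ with the product Einstein metric for which $\Ric=2p+1$. By \cite{Ketterer} it is a noncollapsed $\RCD$ space of dimension $2p+3$. Cutting off the volume form of $S^p$ at distance $\sigma$ from the poles produces a derivative of squared norm $O(\sigma)$, so this form is a closed element of $\Hd$. If $\rho$ is the distance from a pole, the form pairs nontrivially with the compactly supported closed form $d\chi(\rho/\sigma)\wedge\vol_{S^{p+2}}$. Hence it is not exact near the pole, and $H^p_{\dR}(Y)\neq0=H^p(Y,\R)$. This class is accounted for by the intersection cohomology of $Y$, whereas no topological invariant accounts for the classes in Theorem \ref{thm:main}.
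\end{rem}

\subsection{The weak and the strong exterior derivative}

The tubes of type $3$ have two further consequences.

\begin{thm}\label{thm:HW}
Let $n\geq9$ and let $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item In degree $4$, the space $\Hd$ has infinite codimension in $\Wd$.
\item The classes of the forms $\beta\in\HH$ with $d\beta=0$ and $\delta\beta=0$ form a subspace of infinite codimension in $H^5_{\dR}(X)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\omega_i$ and $\zeta_i$ be the forms of Lemma \ref{lem:forms} for the tubes of type $3$, and let $\zeta$ be a nontrivial finite linear combination of the $\zeta_i$. By Lemma \ref{lem:sobolev} the $4$-form $\zeta$ lies in $\Wd$. By Lemma \ref{lem:forms} the closed form $d\zeta$ lies in $\Hd$, and $\int d\zeta\wedge\omega_i\neq0$ for some $i$. Lemma \ref{lem:pairing}(i) shows that the class of $d\zeta$ in $H^5_{\dR}(X)$ is not zero. In particular $\zeta\notin\Hd$, which proves (i).

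Suppose that this class is represented by some $\beta\in\HH$ with $\delta\beta=0$. Then $\beta$ is orthogonal to the closure of $d\Hd$, which contains $\beta-d\zeta$. By Lemma \ref{lem:sobolev}(ii) we get
\[
\|\beta\|_2^2=\langle d\zeta,\beta\rangle=\langle\zeta,\delta\beta\rangle=0.
\]
This is a contradiction. Hence the infinite dimensional span of the classes of the $d\zeta_i$ meets the subspace in (ii) only in $0$.
\end{proof}

\begin{rem}
By orthogonal projection, every class in $H^p_{\dR}(X)$ has a unique representative in $\Hd$ which is closed and coclosed. Theorem \ref{thm:HW} shows that this representative need not lie in $\HH$, the form domain of the Hodge Laplacian of \cite{Gigli}. In higher degrees, the Hodge theorem of \cite[Section 3.5.2]{Gigli} therefore has to be read as a statement about closed and coclosed forms in $\Hd$. The Laplacians which belong to these two notions are also distinguished in \cite{Alex}.
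\end{rem}

\end{document}
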